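# Partial Effects in Nonlinear Panel Models without Index or Stationarity Restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much can be learned about average effects in a nonlinear panel model with unrestricted fixed effects when the structural function and the error distribution are unknown and change freely over time. We assume only that mean outcomes vary smoothly with a $d$-dimensional individual effect and that the covariates satisfy an observable overlap condition. Under strict exogeneity and arbitrary serial correlation, the identified set for the time-averaged structural function shrinks at the rate $\max\{T^{-1},T^{-1/2-s/d}\}$, where $s$ is the smoothness. This rate is sharp up to logarithms. With arbitrary dynamics and feedback, the observed history is automatically an approximate control variable, with error of order $d\log T/T$. For binary outcomes, this is the exact order of the identified set at every nondegenerate distribution of the data. Finally, we let individual responses deviate from an unknown common component by a function in a general class. The largest identified set then has the same diameter, up to constants, as the per-period minimax regret of online prediction with that class. Average effects are therefore identified in long panels if and only if the heterogeneity is online learnable.

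## 1 Introduction

Empirical work with panel data rests on the idea that an unobserved confounder does less harm when it is constant over time. We ask how much less, in the model
$$Y_{it}=g_t(X_{it},C_i,U_{it}),\qquad i=1,\dots,N,\quad t=1,\dots,T.\tag{1.1}$$
The covariates are $X_{it}$, the individual effects are $C_i$, and the errors are $U_{it}$. The function $g_t$ and the distribution of $U_{it}$ are unknown, and nothing links them across periods. One example is the binary response model
$$Y_{it}=1(X_{it}'\beta_0+\delta_t+\lambda_t'C_i-U_{it}\ge 0)\tag{1.2}$$
with unknown, time-varying error distributions. The targets are the average structural function (ASF), the average partial effect (APE) and the average marginal effect (AME), each averaged over the $T$ periods.

Under fixed effects, the distribution of $C_i$ given the covariates is unrestricted, and these quantities are not point identified. Liu, Poirier and Shiu (2021, henceforth LPS) restore identification by assuming that this distribution depends on the covariates through a known index. They also show that, without the index, the sharp bounds on the ASF are trivial when $X_{it}'\beta_0$ is continuous. Other approaches assume time homogeneity, a known link, or that the data reveal $C_i$.

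This paper finds the size of the identified set when none of these assumptions is made. A fixed effect can confound any given period, but it cannot confound many of them. Three theorems make this precise.

First, we keep the model of LPS, drop their index assumption, and suppose that mean outcomes are $s$-smooth in $C_i\in[0,1]^d$. Up to logarithms, the largest identified set has diameter $1/T$ if $d\le 2s$ and $T^{-1/2-s/d}$ otherwise (Theorem 2.1). This covers (1.2) with nonstationary, serially correlated errors of unknown distribution.

Second, we allow outcomes and covariates to depend on the past in any way. We show that the bias from controlling for the observed history in a given period is bounded by the information that this period reveals about $C_i$. Summing over periods gives an error of order $d\log T/T$. We then show that no other use of the data improves this order (Theorem 2.2).

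Third, we replace finite dimension by a general class of individual responses. The largest identified set has diameter equal, up to constants, to $R_T/T$, where $R_T$ is the minimax regret of predicting with that class under square loss (Theorem 2.3). This gives a necessary and sufficient condition for identification in long panels.

All bounds hold at finite $T$. They do not give point identification in a short panel, and our lower bounds show that this is impossible under our assumptions.

### Related Literature

One branch of the literature restricts the dependence between $C_i$ and the covariates. It includes Altonji and Matzkin (2005), Bester and Hansen (2009), Arkhangelsky and Imbens (2024) and LPS. We impose no index, exchangeability or assignment model.

A second branch leaves this dependence free and restricts how the outcome equation changes over time. Chernozhukov et al. (2013) obtain bounds that shrink with $T$ under time homogeneity; see also Chernozhukov et al. (2026). Botosaru and Muris (2022) and Botosaru, Loh and Muris (2026) use stationarity of the errors. Hahn and Newey (2004), Davezies, D'Haultfœuille and Laage (2021), Bonhomme, Dano and Graham (2023) and Beyhum et al. (2026) work with a specified likelihood. Such structure can yield much smaller sets than ours. We know of no earlier sharp rate for the identified set without it.

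A third branch uses other periods as proxies for $C_i$. Deaner (2018) and Ishimaru (2026) assume completeness. Feng (2020), Athey and Imbens (2025) and Zhang (2026) study nonlinear factor models with large $T$; Zhang allows dynamic selection under an informativeness condition. The idea that past outcomes or many treatments can stand in for a confounder appears in Wang and Blei (2019) and Arkhangelsky and Hirshberg (2023), the latter being closest in spirit to Theorem 2.2. We need no completeness, rank or informativeness condition.

Several of our tools are borrowed. Bounding cumulative learning by the chain rule for information is standard (Clarke and Barron 1990; Gossner 2011). Jiang, Wei and Kocaoglu (2023) bound cross-sectional effects using the entropy of a confounder. Theorem 2.1 combines the $\varepsilon$-net argument of Haussler and Welzl (1987) with Maurey's sampling method, as refined by Makovoz (1996) and Siegel and Xu (2024). Theorem 2.3 uses the dual representation of regret studied by Rakhlin and Sridharan (2014).

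Section 2 contains the identification results, Section 3 treats estimation, and Section 4 concludes. All proofs are in the Appendix.

## 2 Model and Identification

### 2.1 Model and Estimands

We omit the subscript $i$ and write $\mathbf X=(X_1,\dots,X_T)$. Outcomes lie in $[0,1]$; other outcomes can be studied through indicators. If $g_t$ depends on the covariates through $X_t'\beta_0$ and $\beta_0$ is identified, $X_t$ may be read as this index throughout.

**Assumption A1 (Model).** For each $t$, $Y_t=g_t(X_t,C,U_t)$ and $U_t\perp\mathbf X\mid C$.

This is the exogeneity condition of LPS. It leaves the distribution of $C\mid\mathbf X$ and the serial dependence of the errors unrestricted. Let $Y_t(x)=g_t(x,C,U_t)$ be the potential outcome, and define
$$m_t(x,c)=E[Y_t(x)\mid C=c],\qquad \varphi_t(x\mid\mathbf X)=E[m_t(x,C)\mid\mathbf X].$$
Thus $\varphi_t(x\mid\mathbf X)$ is the mean counterfactual outcome of units with covariate path $\mathbf X$. Our main estimands are
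$$\mathrm{ASF}(x)=\frac1T\sum_{t=1}^TE[Y_t(x)],\qquad \theta=\int\mathrm{ASF}(x)\,\pi(dx),$$
where $\pi$ is a given probability measure on a compact set $\mathcal X$ of covariate values. For a discrete covariate, a point mass $\pi=\delta_u$ gives $\theta=\mathrm{ASF}(u)$, and differences of such terms are average treatment effects. For a continuous scalar covariate, we also consider
$$\mathrm{APE}(x)=\frac{d}{dx}\mathrm{ASF}(x),\qquad \mathrm{AME}=\frac1T\sum_tE[\partial_xm_t(X_t,C)].$$

A *structure* specifies the functions $g_t$ and the joint law of all variables. The *identified set* of a parameter is the set of its values over the structures that satisfy the stated assumptions and generate the observed distribution.

### 2.2 Identifying Assumptions

A function is *$(s,L)$-smooth* if its derivatives of order up to $\lceil s\rceil-1$ are bounded by $L$, and those of the highest order are Hölder with exponent $s-\lceil s\rceil+1$ and constant $L$. We take $s>0$ and $L\ge1$.

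**Assumption A2 (Smooth heterogeneity).** $C\in[0,1]^d$. For every $t$, $m_t(x,c)$ is $(s,L)$-smooth in $c$ for each $x\in\mathcal X$, and $L$-Lipschitz in $x\in\mathcal X$ for each $c$.

Model (1.2) satisfies A2 with $s=1$ if $C$ and $\lambda_t$ are bounded and the errors are independent of $C$ with uniformly bounded densities. Some continuity is needed to give the dimension of $C$ any content, since one real number can encode a separate confounder for every period. LPS impose none, which is why our results do not conflict with their Corollary 2.1.

**Assumption A3 (Overlap).** There is $B\ge1$ such that $P(X_t\in\cdot\mid X_1,\dots,X_{t-1})\ge\pi(\cdot)/B$ almost surely for every $t$.

This assumption involves observables only. It allows bounded, serially dependent and nonstationary covariates.

### 2.3 Identification under Strict Exogeneity

Let $\rho_T=\max\{T^{-1},T^{-1/2-s/d}\}$.

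**Theorem 2.1.** Let $T\ge2$. There is a constant $K$, depending only on $(d,s,L,\mathcal X)$, with the following properties.

1. If two structures satisfy A1–A3 and generate the same observed distribution, their counterfactual means $\varphi_t$ and $\varphi_t'$ satisfy
$$\frac1T\sum_{t=1}^TE\int\big|\varphi_t(x\mid\mathbf X)-\varphi_t'(x\mid\mathbf X)\big|\,\pi(dx)\le KB(\log T)^{5/2}\rho_T.\tag{2.1}$$
In particular, the right side bounds the diameter of the identified set for $\theta$.

2. Let the $X_t$ be independent fair coins and let $\pi=\delta_1$. There is a distribution of binary outcomes at which the identified set for $\theta$ has diameter at least $\rho_T/K$. This remains true if A1 is strengthened to $(U_1,\dots,U_T)\perp\mathbf X\mid C$.

To see why part 1 holds, note that $\varphi_t-\varphi_t'$ must vanish at the $T$ realized points $(t,X_t)$. By A2, this difference lies in a set of functions with small metric entropy. By A3, a function from such a set is unlikely to vanish at all the realized points unless it is small almost everywhere.

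Averaging over time is essential. The proof of part 2 also shows that the identified set for the ASF of a single period need not shrink. Because (2.1) controls absolute errors, however, two equivalent structures must nearly agree in most periods.

**Corollary 2.1.** Under A1–A3, suppose that $X_t\in\mathcal X=[0,1]$, that $\pi$ is uniform, and that every $m_t(\cdot,c)$ is $(\alpha,L)$-smooth with $\alpha>1$. Let $\Delta_T$ be the right side of (2.1). For a constant $K'$ depending only on $(\alpha,L)$, the identified set for $\mathrm{ASF}(x)$ has diameter at most $K'\Delta_T^{\alpha/(\alpha+1)}$. The identified sets for $\mathrm{APE}(x)$ and the AME have diameter at most $K'\Delta_T^{(\alpha-1)/(\alpha+1)}$.

We do not claim that the exponents in this corollary are sharp.

### 2.4 The History as a Control Variable

We now allow dynamics and feedback. Let $H_t$ collect everything observed before $X_t$. It includes $(H_{t-1},X_{t-1},Y_{t-1})$ and any other predetermined covariates.

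**Assumption A1† (Dynamic model).** For each $t$, $Y_t=g_t(X_t,H_t,C,U_t)$ and $U_t\perp(X_t,H_t)\mid C$.

The distribution of $X_t$ given $(H_t,C)$ is unrestricted. Now $Y_t(x)=g_t(x,H_t,C,U_t)$, so $\theta$ concerns the current effect of the covariate, holding the past at its realized value. Write $m_t(x,h,c)=E[g_t(x,h,c,U_t)\mid C=c]$.

**Assumption A2†.** $C\in[0,1]^d$, and every $m_t(x,h,\cdot)$ is $L$-Lipschitz in the maximum norm.

**Assumption A3†.** $P(X_t\in\cdot\mid H_t)\ge\pi(\cdot)/B$ almost surely for every $t$.

Define the observable quantities
$$r_t(x,h)=E[Y_t\mid X_t=x,H_t=h],\qquad \theta^\circ=\frac1T\sum_{t=1}^TE\int r_t(x,H_t)\,\pi(dx).$$
This is the control function formula of LPS, with the history in place of their index. It would equal $\theta$ if there were no individual effects. Below, $\mathrm{Ent}$ denotes Shannon entropy in natural units.

**Theorem 2.2.** Let A1† and A3† hold.

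1. Let $\hat C$ be a countably valued function of $C$. Suppose that every $m_t(x,h,\cdot)$ varies by at most $\varepsilon$ on each level set of $\hat C$. Then
$$\frac1T\sum_{t=1}^TE\int\big|E[Y_t(x)\mid H_t]-r_t(x,H_t)\big|\,\pi(dx)\le\frac{B\,\mathrm{Ent}(\hat C)}{T}+\varepsilon.\tag{2.2}$$
In particular, under A2†,
$$|\theta-\theta^\circ|\le\frac{Bd}{T}\Big(1+\log\Big(1+\frac{LT}{Bd}\Big)\Big).\tag{2.3}$$

2. Let $T\ge d$ and $\pi=\delta_u$. Take **any** distribution of the data with binary outcomes for which $P(X_t=u\mid H_t)$ and $r_t(u,H_t)$ lie in $[\eta,1-\eta]$ for all $t$. Under A1†–A3†, the identified set contains every $\theta$ with
$$|\theta-\theta^\circ|\le\frac{\eta^2}{200}\,\frac dT\log\frac{8T}{d}.$$

For fixed $L$ and $\eta$, the identified set therefore extends a distance of exact order $(d/T)\log(8T/d)$ on each side of $\theta^\circ$. Computing $\theta^\circ$ requires no knowledge of $d$ or $L$.

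Part 1 follows from the one-period inequality
$$\text{bias in period }t\ \le\ B\cdot I(\hat C;X_t,Y_t\mid H_t)+\varepsilon,$$
where $I$ is conditional mutual information. Confounding requires that the history leave uncertain something about $C$ that moves both the covariate and the outcome. Observing the period then resolves part of this uncertainty, and the total that can be resolved is $\mathrm{Ent}(\hat C)$. Components of $C$ that are never learned do no harm, so no informativeness condition is needed.

**Remark 2.1 (Other latent spaces).** With $J$ latent types, (2.2) gives $|\theta-\theta^\circ|\le B\log J/T$. For two types, $B=2$ and $T=20$, this is below $0.07$. For unbounded $C\in\mathbb R^d$, cubes of side $1/k$ give $\mathrm{Ent}(\hat C)\le\mathrm{Ent}(\lfloor C\rfloor)+d\log k$.

**Remark 2.2 (Serial independence).** In the static model, A1† holds if $U_1,\dots,U_T$ and $\mathbf X$ are mutually independent given $C$. Subject to A2† and A3†, the exponent of $T$ then no longer depends on $d$, in contrast with Theorem 2.1.

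### 2.5 A General Characterization

Individual heterogeneity need not be finite dimensional. Each unit may, for instance, have its own nonparametric response to other covariates. Let $X_t\in\{0,1\}$ and $\pi=\delta_1$. Let $W_t$ be a component of $H_t$ with values in a set $\mathcal W$, which we take to be countable to avoid questions of measurability.

Let $\mathcal F$ be a nonempty class of functions $\mathcal W\to[-1,1]$ that is *star-shaped*: $\kappa f\in\mathcal F$ whenever $f\in\mathcal F$ and $\kappa\in[0,1]$.

**Assumption A4 (General heterogeneity).** For each $t$,
$$m_t(1,H_t,C)=\mu_t(H_t)+f_C(W_t),\qquad P(X_t=1\mid H_t,C)\ge\eta,$$
where the functions $\mu_t$ are unknown and unrestricted, and $f_C\in\mathcal F$.

Unlike A3†, this overlap condition is conditional on $C$. Let $\mathrm{Diam}_T(\mathcal F)$ be the supremum, over distributions of the data, of the diameter of the identified set for $\theta$ under A1† and A4.

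We compare this quantity with the value of a prediction game. In round $t$, a forecaster sees $w_t\in\mathcal W$, announces $\hat\ell_t\in[-1,1]$, and then sees a label $\ell_t\in\{-1,1\}$. The minimax regret is
$$R_T(\mathcal F)=\inf_{\text{forecasters}}\ \sup_{(w_t,\ell_t)_{t\le T}}\Big\{\sum_{t=1}^T(\ell_t-\hat\ell_t)^2-\inf_{f\in\mathcal F}\sum_{t=1}^T(\ell_t-f(w_t))^2\Big\}.$$
The class is *online learnable* if $R_T(\mathcal F)=o(T)$.

**Theorem 2.3.** For every star-shaped $\mathcal F$, every $T$ and every $\eta\in(0,1/4]$,
$$\frac{R_T(\mathcal F)}{544\,T}\ \le\ \mathrm{Diam}_T(\mathcal F)\ \le\ \frac{8R_T(\mathcal F)}{\eta^2\,T}.$$
Moreover, every structure satisfying A1† and A4 has $|\theta-\theta^\circ|\le4R_T(\mathcal F)/(\eta^2T)$. Hence $\mathrm{Diam}_T(\mathcal F)\to0$ if and only if $\mathcal F$ is online learnable.

The single estimand $\theta^\circ$ is thus optimal, up to constants, for all classes at once. Each known regret rate becomes a sharp rate for the identified set.

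- **Random coefficients.** For bounded linear functions of a fixed number $d$ of regressors, the rate is $d\log T/T$ (Vovk 2001).
- **Individual regression functions.** For $\alpha$-smooth functions of $d_W$ covariates, the rate is $T^{-2\alpha/(2\alpha+d_W)}$ if $\alpha>d_W/2$ and $T^{-\alpha/d_W}$ if $\alpha<d_W/2$, up to logarithms (Rakhlin and Sridharan 2014).
- **Individual thresholds.** For the functions $\kappa1(w\ge c)$ on the rationals in $[0,1]$, the set does not shrink. With fair-coin labels, bisection produces points $w_t$ such that some threshold function equals one exactly when $\ell_t=1$. This gives $R_T\ge T/2$. Continuity in $C$ therefore cannot simply be dropped from Theorem 2.2, even when $C$ is scalar.

## 3 Estimation

When $T$ is fixed and the data are discrete, $\theta^\circ$ is a smooth function of cell probabilities. A standard confidence interval for $\theta^\circ$, widened by (2.3), then covers $\theta$. The number of cells is exponential in $T$, however. We now show that polynomially many units suffice if the past enters through a known summary, such as a few lags.

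**Assumption B1.** The units are i.i.d., A1† holds, $X_t\in\{0,1\}$, $\pi=\delta_1$, $C\in[0,1]^d$, and $P(X_t=1\mid H_t,C)\ge\eta$. For a known function $W_t\in[0,1]^{d_W}$ of $H_t$, the mean $m_t(1,H_t,C)$ is an $L$-Lipschitz function of $(W_t,C)$.

**Assumption B2.** $P(X_t=1\mid H_t,C)$ is also an $L$-Lipschitz function of $(W_t,C)$.

These functions are unknown and may differ across periods. Put $D=d+d_W$ and $\varepsilon=\max\{N^{-1/(D+2)},T^{-1/2}\}$. The estimator has three steps.

1. Define an *expert* as a choice of one function for each period, from an $\varepsilon$-net of the $L$-Lipschitz functions $[0,1]^D\to[0,1]$, and one value of $C_i$ for each unit, from an $\varepsilon$-grid.
2. Go through the observations unit by unit, in time order. Let $\hat m_{it}$ be the average of the experts' predictions, with weights proportional to $\exp(-\tfrac12\text{past loss})$ for the loss $X(Y-\text{prediction})^2$. Define $\hat p_{it}$ likewise, using the loss $(X-\text{prediction})^2$ and functions with values in $[\eta,1]$.
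3. Compute
$$\tilde\theta=\frac1{NT}\sum_{i,t}\hat m_{it},\qquad \hat\theta=\tilde\theta+\frac1{NT}\sum_{i,t}\frac{X_{it}(Y_{it}-\hat m_{it})}{\hat p_{it}}.$$

The correction in $\hat\theta$ is that of Robins, Rotnitzky and Zhao (1994). Lee and Ma (2024) combine it with online regression in adaptive experiments.

**Proposition 3.1.** Let $T\ge2$ and $v_{NT}=\log T/T+N^{-2/(D+2)}$. Under B1, $E|\tilde\theta-\theta|\le Kv_{NT}^{1/2}$. Under B1 and B2, $E|\hat\theta-\theta|\le K(v_{NT}+N^{-1/2})$. The constant $K$ depends only on $(D,L,\eta)$.

The first estimator is consistent under arbitrary feedback, whatever the relative growth of $N$ and $T$. The second reaches the order of (2.3) once $N$ exceeds a power of $T$. These are statements about sample size; we do not claim that the estimators are cheap to compute.

## 4 Conclusion

Time invariance of a smooth, finite-dimensional individual effect is enough to determine average partial effects in long panels. It requires no index, stationarity, known link or completeness. We found the rate at which the identified set shrinks under strict exogeneity and under feedback, and showed that for general heterogeneity this rate is the regret of online prediction.

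Three questions remain open: the logarithmic factor in Theorem 2.1, the need for $\log T$ in static models with serially independent errors, and the sharp exponent for the APE.

## Appendix A: Proofs

The value of $K$ may change from line to line. It depends only on the quantities listed in the statement being proved.

### A.1 Proofs for Section 2.3

For a structure satisfying A2, let $\mathcal G$ be the set of functions $(t,x)\mapsto\int m_t(x,c)\,\nu(dc)$ on $\{1,\dots,T\}\times\mathcal X$, where $\nu$ ranges over probability measures on $[0,1]^d$.

**Lemma A.1.** For each integer $1\le k\le T$, the set $\mathcal G$ is covered in the supremum norm by $\exp(Kk\log T)$ balls with centers in $\mathcal G$ and radius $Kk^{-1/2-s/d}\sqrt{\log T}$.

*Proof.* Let $\varepsilon=T^{-1/2-s/d}$. Choose an $\varepsilon$-net $\mathcal X_0$ of $\mathcal X$ with at most $T^K$ points, and put $\mathcal J=\{1,\dots,T\}\times\mathcal X_0$. Centers can be moved into $\mathcal G$ by doubling the radius, and members of $\mathcal G$ are $L$-Lipschitz in $x$. It therefore suffices to construct a cover for the supremum over $\mathcal J$.

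Divide $[0,1]^d$ into $\lceil k^{1/d}\rceil^d\le2^dk$ congruent cubes. For $j=(t,x)\in\mathcal J$, write $m_t(x,\cdot)=P_j+Q_j$. On each cube, $P_j$ is the Taylor polynomial of degree $\lceil s\rceil-1$ at the center. Then $|Q_j|\le Kk^{-s/d}$.

The integral $\int P_j\,d\nu$ is a linear function, with bounded coefficients, of at most $Kk$ moments of $\nu$ on the cubes. These moments lie in $[-1,1]$ and do not depend on $j$. Rounding them to multiples of $\varepsilon/k$ causes an error of at most $K\varepsilon$ and leaves at most $\exp(Kk\log T)$ possibilities.

For the remainder, draw $c_1,\dots,c_k$ independently from $\nu$. By Hoeffding's inequality and a union bound, with positive probability
$$\max_{j\in\mathcal J}\Big|\int Q_j\,d\nu-\frac1k\sum_{l=1}^kQ_j(c_l)\Big|\le Kk^{-s/d}\sqrt{\frac{\log T}{k}}.$$
On each cube, $Q_j$ is Hölder with exponent $\min\{s,1\}$ and constant $K$. Each $c_l$ can thus be moved, within its cube, to a fixed grid of at most $T^K$ points, at a further cost of $K\varepsilon$. This leaves at most $T^{Kk}$ possibilities. Combining the two parts gives the cover. ∎

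**Proof of Theorem 2.1.** There are three steps.

**Step 1: One scale.** Let $D_t(x)=\varphi_t(x\mid\mathbf X)-\varphi_t'(x\mid\mathbf X)$. By A1, both $\varphi_t(X_t\mid\mathbf X)$ and $\varphi_t'(X_t\mid\mathbf X)$ equal $E[Y_t\mid\mathbf X]$. Hence $D_t(X_t)=0$ almost surely.

The random function $D$ lies in the nonrandom set $\mathcal G-\mathcal G'$. By Lemma A.1, this set is covered by $M_k\le\exp(Kk\log T)$ balls of radius $a_k=Kk^{-1/2-s/d}\sqrt{\log T}$. We enlarge $K$ so that $2a_1\ge1$.

For a center $v$, define
$$E_t(v)=\{x\in\mathcal X:|v_t(x)|>a_k\},\qquad S(v)=\sum_t\pi(E_t(v)).$$
Say that $v$ *survives* if $X_t\notin E_t(v)$ for all $t$. Applying A3 period by period, $v$ survives with probability at most $e^{-S(v)/B}$. Let $S^*$ be the largest $S(v)$ among survivors. Then $P(S^*>z)\le M_ke^{-z/B}$, so $E[S^*]\le B(1+\log M_k)$.

A center within $a_k$ of $D$ survives, because $D_t(X_t)=0$. It also satisfies $\{x\in\mathcal X:|D_t(x)|>2a_k\}\subseteq E_t(v)$. Writing $n(b)=E\sum_t\pi(|D_t|>b)$, we conclude that
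$$n(2a_k)\le KBk\log T.$$

**Step 2: All scales.** The function $n$ is nonincreasing, is at most $T$, and vanishes for $b\ge1$. Let $k^*$ be the largest power of two not exceeding $T$, and let $k$ run over powers of two. Then
$$E\sum_t\int|D_t|\,d\pi=\int_0^1n(b)\,db\le2a_{k^*}T+\sum_{2\le k\le k^*}2a_{k/2}\,n(2a_k)\le KB(\log T)^{3/2}\sum_{k\le k^*}k^{1/2-s/d}.$$
The last sum has at most $K\log T$ terms, each at most $T\rho_T$. This proves part 1.

**Step 3: Lower bound.** Let $n\le T$ be a power of two. Let $z^1,\dots,z^n\in\{-1,1\}^n$ be the orthogonal rows of a Hadamard matrix. Choose $2n+1$ disjoint cubes in $[0,1]^d$ with side of order $n^{-1/d}$, and call their centers $c_0$ and $c_j^\pm$, $j\le n$.

Place a rescaled smooth bump in each cube other than the first. For $a=n^{-s/d}/K$, this gives $(s,L)$-smooth functions $m_t(1,\cdot)$ with values in $[0,1]$ and
$$m_t(1,c_0)=\tfrac12,\qquad m_t(1,c_j^\pm)=\tfrac12\pm az_t^j\qquad(t\le n).$$
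Set $m_t=\frac12$ when $x=0$ or $t>n$.

Let $v=(1-X_t)_{t\le n}$ and $\omega_j=n^{-3/2}\langle v,z^j\rangle$. By orthogonality, $\sum_j\omega_jz^j=n^{-1/2}v$ and $\sum_j\omega_j^2\le1/n$. Hence $\sum_j|\omega_j|\le1$. Given $\mathbf X$, let $C=c_j^{\operatorname{sign}\omega_j}$ with probability $|\omega_j|$, and $C=c_0$ otherwise. Let $Y_t(x)=1(U_t\le m_t(x,C))$, with i.i.d. uniform errors independent of $(C,\mathbf X)$. Then
$$\varphi_t(1\mid\mathbf X)=\tfrac12+an^{-1/2}(1-X_t)\qquad(t\le n).$$
Thus $E[Y_t\mid\mathbf X]=\frac12$ for every $t$, while $\theta=\frac12+a\sqrt n/(2T)$.

For a second structure, keep the law of the observables. Let $C'\in[0,1]^d$ be a one-to-one function of $\mathbf X$, and put $U_t'=Y_t$ and $g_t'(x,c,u)=u$. Joint exogeneity holds because $\mathbf X$ is constant given $C'$. We can take $m_t'\equiv\frac12$, so A2 holds and $\theta'=\frac12$.

The two values differ by at least $n^{1/2-s/d}/(KT)$. Taking $n=1$ or $n=k^*$ proves part 2. With $n=1$, the first-period ASFs differ by an amount that does not depend on $T$. ∎

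**Proof of Corollary 2.1.** Let $f$ be $(\alpha,2L)$-smooth on $[0,1]$ with $|f|\le1$. On an interval of length $b\le1$ containing $x$, $f$ is within $Kb^\alpha$ of its Taylor polynomial at $x$. Norms on polynomials of bounded degree are equivalent, so for $j\in\{0,1\}$,
$$|f^{(j)}(x)|\le Kb^{-j}\big(b^{-1}\|f\|_1+b^\alpha\big).$$
Taking $b=\|f\|_1^{1/(\alpha+1)}$ gives $\|f^{(j)}\|_\infty\le K\|f\|_1^{(\alpha-j)/(\alpha+1)}$.

Apply this to $f=D_t$. The differences between the two structures' ASF, APE and AME are the time averages of the expectations of $D_t(x)$, $\partial_xD_t(x)$ and $\partial_xD_t(X_t)$, respectively. Jensen's inequality and (2.1) finish the proof. ∎

### A.2 Proofs for Section 2.4

We write $\mathrm{KL}$ for Kullback–Leibler divergence and $\mathrm{TV}$ for total variation distance. We use the inequality $\mathrm{TV}^2\le1-e^{-\mathrm{KL}}$ of Bretagnolle and Huber (1979).

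**Proof of Theorem 2.2, part 1.** Assume $\mathrm{Ent}(\hat C)<\infty$. Choose a conditional distribution of $C$ given $(X_t,H_t,\hat C)=(x,h,j)$ that is always concentrated on the level set $\{\hat C=j\}$. Let $\hat m_t(x,h,j)$ be the mean of $m_t(x,h,C)$ under it. By A1†, $\hat m_t$ is a version of $E[Y_t\mid X_t,H_t,\hat C]$. Also, $|\hat m_t(x,H_t,\hat C)-m_t(x,H_t,C)|\le\varepsilon$ for all $x$.

**Step 1: One period.** Condition on $H_t=h$ and drop $(t,h)$ from the notation. Let $e$ be the law of $X$, and $e_j$ its law given $\hat C=j$. Let $k_j(x)$ be the divergence of the law of $Y$ given $(X,\hat C)=(x,j)$ from its law given $X=x$. Then
$$I(\hat C;X,Y)=\sum_jP(\hat C=j)\Big\{\mathrm{KL}(e_j\|e)+\int k_j\,de_j\Big\}.\tag{A.1}$$

Put $\Delta_j(x)=\hat m(x,j)-r(x)$. Since $Y\in[0,1]$, $|\Delta_j(x)|$ is at most the total variation distance between these two laws. Hence $\log(1-\Delta_j^2)\ge-k_j$, $e_j$-almost everywhere.

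By A3†, $\omega=d\pi/de\le B$. Let $\tau(x)$ be the sign of $E[\Delta_{\hat C}(x)]$, and put $z_j=\tau\omega\Delta_j/B$. Then $|z_j|\le|\Delta_j|\le1$, and $e_j$-almost everywhere
$$\log(1-z_j)=\log(1-z_j^2)-\log(1+z_j)\ge-k_j-z_j.$$
By Jensen's inequality,
$$\int\log(1-z_j)\,de_j-\mathrm{KL}(e_j\|e)\le\log\int(1-z_j)\,de\le-\int z_j\,de.$$
Together these give
$$\int z_j\,de-\int z_j\,de_j\le\mathrm{KL}(e_j\|e)+\int k_j\,de_j.$$

Now average over $j$. The second term on the left averages to $E[\tau(X)\omega(X)(Y-r(X))]/B=0$. The first averages to $B^{-1}\int|E[\Delta_{\hat C}(x)]|\,\pi(dx)$. By (A.1),
$$\int\big|E[\hat m(x,\hat C)]-r(x)\big|\,\pi(dx)\le B\,I(\hat C;X,Y).$$

**Step 2: Summing over periods.** Replacing $\hat m_t$ by $m_t$ costs at most $\varepsilon$ in each period. Since $H_{t+1}$ contains $(H_t,X_t,Y_t)$, the chain rule gives
$$\sum_tI(\hat C;X_t,Y_t\mid H_t)\le\mathrm{Ent}(\hat C).$$
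This proves (2.2). Under A2†, let $\hat C$ index cubes of side $1/k$, with $k=\lceil LT/(Bd)\rceil$. Then $\mathrm{Ent}(\hat C)\le d\log k$ and $\varepsilon=L/k\le Bd/T$, which gives (2.3). ∎

**Proof of Theorem 2.2, part 2.** Write $e_t=P(X_t=u\mid H_t)$ and $r_t=r_t(u,H_t)$ for the given distribution.

**Step 1: The individual effect.** Let $J=\lfloor\log_9(1+8T/d)\rfloor\ge1$. Let $\xi_{lj}\in\{0,1\}$, for $1\le l\le d$ and $0\le j<J$, be independent fair bits, independent of $H_1$. Define the coordinates of $C$ by
$$C_l=\sum_{j<J}2\,\xi_{lj}\,3^{-j-1}.$$
Two values of $C_l$ with different $j$th bits are at least $3^{-j-1}$ apart. So $\xi_{lj}$ extends to a $3^{j+1}$-Lipschitz function from $[0,1]^d$ to $[0,1]$.

Give bit $(l,j)$ its own block of $9^j$ consecutive periods. This uses $d(9^J-1)/8\le T$ periods.

**Step 2: The structure.** Fix $\kappa\in[0,\eta/3]$ and $\tau\in\{-1,1\}$. In the block of the bit $\xi=\xi_{lj}$, let $\delta=\kappa3^{-j}$. Define recursively
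$$q_t=P(\xi=1\mid H_t),\qquad P(X_t=u\mid H_t,C)=e_t+\delta(\xi-q_t),$$
$$q_t^+=P(\xi=1\mid H_t,X_t=u),\qquad m_t(u,H_t,C)=r_t-\tau\delta(\xi-q_t^+).$$
All other conditional laws are the observed ones and do not depend on $C$. These are the law of $X_t$ given $H_t$ and $X_t\ne u$, the law of outcomes at $x\ne u$, the laws of the other covariates, and all laws outside the blocks. Outcomes are generated as $1(U_t\le m_t)$ with independent uniform errors.

All probabilities lie in $[0,1]$, and $m_t$ is Lipschitz in $c$ with constant $3\kappa\le L$. Both perturbations have conditional mean zero given the preceding observables. By induction, the structure generates exactly the given distribution.

**Step 3: The bias.** Bayes' rule gives $q_t^+-q_t=\delta q_t(1-q_t)/e_t$. Therefore
$$E[Y_t(u)\mid H_t]-r_t=\tau\delta^2q_t(1-q_t)/e_t.\tag{A.2}$$

The posterior $q_t$ is a martingale and equals $\frac12$ at the start of the block. Observing $X_t$ changes it by an increment with conditional variance
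$$\frac{\delta^2q_t^2(1-q_t)^2}{e_t(1-e_t)}\le\frac{\delta^2}{8\eta}.$$
The same bound holds for the increment from observing $Y_t$. Throughout the block, therefore,
$$E[(q_t-\tfrac12)^2]\le\frac{9^j\delta^2}{4\eta}=\frac{\kappa^2}{4\eta}\le\frac1{72},$$
and so $E[q_t(1-q_t)]\ge\frac15$.

By (A.2), each of the $dJ$ blocks adds at least $\kappa^2/5$ to $\tau T(\theta-\theta^\circ)$. Since $J\ge\frac12\log_9(8T/d)$, the choice $\kappa=\eta/3$ yields
$$\tau(\theta-\theta^\circ)\ge\frac{\eta^2dJ}{45T}\ge\frac{\eta^2}{200}\,\frac dT\log\frac{8T}d.$$
Finally, the law of $H_t$ does not depend on $\kappa$, and (A.2) is bounded and continuous in $\kappa$. So $\theta$ is continuous in $\kappa$, and it equals $\theta^\circ$ at $\kappa=0$. All intermediate values are attained. ∎

### A.3 Proofs for Section 2.5

**Proof of Theorem 2.3.** Write $R_T=R_T(\mathcal F)$, $m_t=m_t(1,H_t,C)$, $r_t=r_t(1,H_t)$ and $e_t=P(X_t=1\mid H_t)$.

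**Step 1: Upper bound.** Take a structure satisfying A1† and A4. Put
$$\gamma_t=r_t-\mu_t(H_t)=E[f_C(W_t)\mid H_t,X_t=1]\in[-1,1],$$
and $\Delta_t=m_t-r_t=f_C(W_t)-\gamma_t$. Thus $T(\theta-\theta^\circ)=\sum_tE[\Delta_t]$. Let $\tau$ be the sign of this sum, let $\kappa=\eta/2$, and define
$$\zeta_t=\frac{\eta\tau}4\Big(1-\frac{X_t}{e_t}\Big)+\frac14X_t(Y_t-r_t).$$
Then $|\zeta_t|\le\frac12$ and $E[\zeta_t\mid H_t]=0$.

By A1†, $E[X_t\Delta_t/e_t]=0$ and $E[X_t(Y_t-r_t)\Delta_t]=E[X_t\Delta_t^2]$. The latter is at least $\eta E[\Delta_t^2]$ by A4. Hence
$$E[\zeta_t\Delta_t]\ge\frac\eta4\big(\tau E[\Delta_t]+E[\Delta_t^2]\big).\tag{A.3}$$

Using independent randomization, draw labels $\ell_t\in\{-1,1\}$ with mean $\kappa\gamma_t+\zeta_t$. Feed $(W_t,\ell_t)$ to a forecaster whose regret never exceeds $R_T+\epsilon$. Given $H_t$ and the past labels, $\ell_t$ has mean $\kappa\gamma_t$ and $\hat\ell_t$ is known. So $E[(\ell_t-\hat\ell_t)^2]\ge E[(\ell_t-\kappa\gamma_t)^2]$.

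The regret bound holds on every path, so we may compare with the random function $\kappa f_C\in\mathcal F$:
$$R_T+\epsilon\ge E\sum_t\big[(\ell_t-\kappa\gamma_t)^2-(\ell_t-\kappa f_C(W_t))^2\big]=E\sum_t\big[2\kappa\zeta_t\Delta_t-\kappa^2\Delta_t^2\big].$$
By (A.3), the right side is at least $(\eta^2/4)\,T|\theta-\theta^\circ|$. Letting $\epsilon\to0$ gives both upper bounds.

**Step 2: A least favorable label process.** Assume $R_T>0$, since otherwise the lower bound is trivial. Put $V_T=-\inf_f\sum_t(\ell_t-f(w_t))^2$. Backward induction gives $R_T=V_0$, where
$$V_{t-1}=\sup_{w_t}\min_{\hat\ell_t}\max_{\ell_t}\big\{(\ell_t-\hat\ell_t)^2+V_t\big\}=\sup_{w_t}\max_{\gamma\in[-1,1]}E_\gamma\big[(\ell_t-\gamma)^2+V_t\big].$$
Here $E_\gamma$ refers to a label with mean $\gamma$. The second equality is the minimax theorem, since the expected payoff is convex in $\hat\ell_t$ and linear in $\gamma$.

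Fix $0<\epsilon<R_T$ and choose near maximizers at each node. We obtain points $w_t$ and means $\gamma_t$ that depend on the past labels. We also obtain a function $f^\ell\in\mathcal F$ that depends on the whole label path. Now let $\Delta_t=f^\ell(w_t)-\gamma_t\in[-2,2]$, and set
$$A=E\sum_t(\ell_t-\gamma_t)\Delta_t,\qquad Q=E\sum_t\Delta_t^2.$$
By construction, $2A-Q\ge R_T-\epsilon$. In particular,
$$Q\le2A,\qquad A\ge(R_T-\epsilon)/2.\tag{A.4}$$

**Step 3: A confounded panel.** Let $C=(\ell_1,\dots,\ell_T)$ and $W_t=w_t$. Include $\ell_{t-1}$ among the covariates observed at the start of period $t$. Put $\kappa=1/34$. Given $C$, draw independently
$$X_t\sim\text{Bernoulli}\Big(\frac12+\frac{\ell_t-\gamma_t}8\Big),\qquad Y_t(1)\sim\text{Bernoulli}\Big(\frac12+\kappa\Delta_t\Big),$$
and set $Y_t(0)=0$. Then A1† and A4 hold with $\mu_t=\frac12-\kappa\gamma_t$ and $f_C=\kappa f^\ell$.

Past outcomes may carry information about future labels, so $b_t=E[\ell_t-\gamma_t\mid H_t]$ need not vanish. To bound it, let $P$ be the joint law of labels, covariates and outcomes, and let $P^0$ be this law with $\kappa=0$. Conditioning on labels and covariates, and bounding each Bernoulli divergence by the chi-square divergence, gives $\mathrm{KL}(P\|P^0)\le4\kappa^2Q$.

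Under $P^0$, $\ell_t$ has mean $\gamma_t$ given $H_t$. Apply the chain rule in the order $\ell_1,X_1,Y_1,\ell_2,\dots$, and keep only the label terms. Pinsker's inequality then gives $\mathrm{KL}(P\|P^0)\ge\frac12\sum_tE[b_t^2]$. Hence
$$\sum_tE[b_t^2]\le8\kappa^2Q.\tag{A.5}$$

**Step 4: The bias.** We have $e_t=\frac12+b_t/8\ge\frac14$, so $|1/e_t-2|\le|b_t|$. Therefore
$$r_t-E[m_t\mid H_t]=\frac{\kappa}{8e_t}\Big(E[(\ell_t-\gamma_t)\Delta_t\mid H_t]-b_tE[\Delta_t\mid H_t]\Big)\ge\frac\kappa8\Big(2E[(\ell_t-\gamma_t)\Delta_t\mid H_t]-6|b_t|\,E[\,|\Delta_t|\mid H_t]\Big).$$
Sum over $t$ and take expectations. The Cauchy–Schwarz inequality, (A.5) and (A.4) give
$$T(\theta^\circ-\theta)\ge\frac\kappa8\big(2A-12\sqrt2\,\kappa Q\big)\ge\frac{\kappa A}8\big(2-24\sqrt2\,\kappa\big)\ge\frac{A}{272}\ge\frac{R_T-\epsilon}{544}.$$

The same observed distribution is generated by a structure with constant $C$, $f_C=0$ and $\mu_t=r_t$. That structure satisfies A1† and A4 and has $\theta=\theta^\circ$. Letting $\epsilon\to0$ completes the proof. ∎

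### A.4 Proofs for Section 3

**Proof of Proposition 3.1.** We use two standard facts.

- The $L$-Lipschitz functions $[0,1]^D\to[0,1]$ have an $\varepsilon$-net in the supremum norm with at most $\exp(K\varepsilon^{-D})$ elements (Kolmogorov and Tikhomirov 1959).
- For square loss on $[0,1]$, exponential weighting of $M$ experts with rate $\frac12$ has, on every sequence, cumulative loss at most $2\log M$ above that of each expert (Cesa-Bianchi and Lugosi 2006, Section 3.3).

By the first fact, $\log M\le K(T\varepsilon^{-D}+N\log T)\le KNTv_{NT}$.

Condition on $C_1,\dots,C_N$. Write $m_{it}$ and $p_{it}$ for the true conditional mean and treatment probability. Some expert is always within $K\varepsilon$ of $m_{it}$. For any prediction $a$ based on earlier units and $H_{it}$, the conditional expectation of $X_{it}\{(Y_{it}-a)^2-(Y_{it}-m_{it})^2\}$ is $p_{it}(a-m_{it})^2$. The second fact therefore gives
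$$\eta\,E\sum_{i,t}(\hat m_{it}-m_{it})^2\le2\log M+KNT\varepsilon^2\le KNTv_{NT}.$$
Under B2, the same argument gives $E\sum_{i,t}(\hat p_{it}-p_{it})^2\le KNTv_{NT}$.

The quantity $\bar m=(NT)^{-1}\sum_{i,t}m_{it}$ is an average of $N$ i.i.d. variables in $[0,1]$ with mean $\theta$. So $E|\bar m-\theta|\le N^{-1/2}\le v_{NT}^{1/2}$. The bound for $\tilde\theta$ now follows from the Cauchy–Schwarz inequality.

The $(i,t)$ summand of $\hat\theta$ is bounded by $1+1/\eta$. Its conditional mean given the past and the individual effects is
$$m_{it}+\frac{(\hat m_{it}-m_{it})(\hat p_{it}-p_{it})}{\hat p_{it}}.$$
By the Cauchy–Schwarz inequality, the product terms contribute at most $Kv_{NT}$ to $E|\hat\theta-\bar m|$. The deviations from the conditional means are bounded martingale differences and contribute at most $K(NT)^{-1/2}$. Adding $E|\bar m-\theta|$ gives the bound for $\hat\theta$. ∎
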